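\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pos}{\mathrm{pos}}
\newcommand{\lev}{\mathrm{lev}}
\newcommand{\hd}{\mathrm{hd}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\In}{\mathrm{In}}

\title{Deterministic Replacement Paths below $m\sqrt n$\\ at Every Superlinear Density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a directed unweighted graph with $n$ vertices and $m$ edges, and fix a shortest path from $s$ to $t$. The \emph{replacement paths} problem asks for the distance from $s$ to $t$ after the failure of each single edge of this path. Roditty and Zwick [ICALP 2005] solved it in randomized $\Ot(m\sqrt n)$ time. Alon, Chechik and Cohen [ICALP 2019] made this bound deterministic, and Harada and Terao [2026] removed its logarithmic factors.

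We show that for every $\eps>0$ there are $\delta>0$ and a deterministic algorithm with running time $O(mn^{1/2-\delta}+n^{3/2+\eps})$. Thus $m\sqrt n$ can be beaten by a polynomial factor whenever $m\ge n^{1+\Omega(1)}$. Under the $k$-Cycle Hypothesis this range cannot be extended to $m=O(n)$. The same improvement follows for the $k$ simple shortest paths problem.

The algorithm is algebraic. It schedules about $\sqrt n$ related searches so that they reach each vertex in large batches. It then processes the batches with an algorithm that multiplies a sparse matrix by many vectors, at polynomially less than one operation per nonzero entry and vector.
\end{abstract}

\section{Introduction}

When a link of a network fails, traffic has to be rerouted, and one would like to know the cost of every such failure in advance. Recomputing a shortest path for each failure repeats much of the same work. This paper studies how much of that work can be avoided in directed unweighted graphs.

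\medskip\noindent{\bf The Replacement Paths problem} (see, e.g., \cite{MMG89,RZ12,Ber10,Vas11,ACC19,HT26}).
The input is a graph $G=(V,E)$ with $n$ vertices and $m$ edges, and a shortest path $P$ from $s$ to $t$. For each edge $e\in P$ we must output $d_G(s,t,e)$, the distance from $s$ to $t$ in $G\setminus\{e\}$.

\medskip
The algorithms of \cite{RZ12,ACC19,HT26} all perform the equivalent of about $\sqrt n$ breadth-first searches. They differ in how they choose the searches. We use slightly more searches and make each one polynomially cheaper than reading the graph.

\subsection{Beating the Replacement Paths Bound of Roditty and Zwick}

Alon, Chechik and Cohen \cite{ACC19} derandomized the $\Ot(m\sqrt n)$ algorithm of Roditty and Zwick \cite{RZ12}. The current record is the deterministic $O(m\sqrt n)$ bound of Harada and Terao \cite{HT26}. In dense graphs one can instead use the $\Ot(n^\omega)$ algorithm of Vassilevska Williams \cite{Vas11}, simplified in \cite{CN20}. Even with the recent bound $\omega\le 9/4$ \cite{OAI26}, this beats $m\sqrt n$ only for $m>n^{7/4}$. For $m\le n^{3/2}$, merely writing down an $n\times n$ matrix is too slow. Our main result gives a polynomial improvement at every superlinear density.

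\begin{theorem}\label{thm:main}
For every $\eps>0$ there are $\delta>0$ and a deterministic algorithm that solves the replacement paths problem in unweighted directed graphs in time
\[
O\big(mn^{1/2-\delta}+n^{3/2+\eps}\big).
\]
In particular, for every $\eps>0$ there is $\delta'>0$ such that graphs with $m\ge n^{1+\eps}$ are handled in $O(mn^{1/2-\delta'})$ time.
\end{theorem}

The algorithm relies on cancellations and is not combinatorial. It therefore does not contradict the conditional lower bound of Vassilevska Williams and Williams \cite{VW18}. The constant $\delta$ is very small: our proof makes $1/\delta$ roughly a tower of height $O(1/\eps)$. On the densest graphs the $\Ot(n^\omega)$ bound remains better.

One would like to drop the second term altogether. The \emph{$k$-Cycle Hypothesis} \cite{AHRVW19,LV20} says that for every $\beta>0$ there is a $k$ such that directed $k$-cycles cannot be detected in $O(m^{2-\beta})$ time. Under this hypothesis the exponent of the second term is optimal up to $\eps$, for all algorithms.

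\begin{theorem}\label{thm:lower}
Under the $k$-Cycle Hypothesis, there is no $\beta>0$ for which replacement paths in unweighted directed graphs with $m=O(n)$ can be computed in $O(n^{3/2-\beta})$ time.
\end{theorem}

Roditty and Zwick \cite{RZ12} reduce finding $k$ simple shortest paths to $O(k)$ computations of a second simple shortest path. Each of these takes one replacement paths computation and one breadth-first search.

\begin{corollary}
For every $\eps>0$ there is $\delta>0$ such that the $k$ simple shortest paths from $s$ to $t$ in an unweighted directed graph can be found deterministically in $O(k(mn^{1/2-\delta}+n^{3/2+\eps}))$ time.
\end{corollary}

\subsection{Multiplying a Sparse Matrix by Many Vectors}

The saving comes from the following theorem, which assumes nothing about the positions of the nonzero entries.

\begin{theorem}\label{thm:product}
For every $0<\eps<1$ there is $0<\gamma\le\eps$ with the following property. Let $z\le n$ and $n^\eps\le K\le n^{O(1)}$. Given a $z\times z$ zero-one matrix $A$ as the list of its $\mu$ ones, and a matrix $Y\in\{0,\ldots,n\}^{z\times K}$, one can compute the integer product $AY$ deterministically in time
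$O\big(K(\mu n^{-\gamma}+zn^{\eps})\big)$.
\end{theorem}

\subsection{Technical Contribution and Our Batching Framework}

Theorem~\ref{thm:product} helps only if many vectors are available at once. Our searches, however, number about $\sqrt n$ and have depth about $\sqrt n$. If they advance one layer at a time, a typical vertex is needed by just one of them in each step. Figure~\ref{fig:framework} shows how we create batches.

\begin{figure}[h]
\centering
\fbox{\parbox{0.93\linewidth}{
{\bf Step 1}: Reduce the problem to slightly more than $\sqrt n$ searches whose distance labels decrease from one search to the next. Run a small fraction of them directly. These approximate the others.\par\smallskip
{\bf Step 2}: Give the shortest-path DAGs of the approximating searches a common schedule, in which every vertex is needed at polynomially fewer than $\sqrt n$ moments.\par\smallskip
{\bf Step 3}: At each moment, hash the searches waiting at the vertices into the columns of a matrix, apply Theorem~\ref{thm:product}, and subtract the collisions.}}
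\caption{The batching framework.}\label{fig:framework}
\end{figure}

Step 2 rests on two observations. First, searches that pass through a common vertex $c$ visit its descendants in the same order, namely by distance from $c$. Second, a vertex with few ancestors cannot lie below a long chain of vertices of large in-degree, and only vertices of large in-degree need batching.

For Theorem~\ref{thm:product} we construct an identity that treats $N^{1-o(1)}$ independent $N\times N$ products together. It uses $N^{2+o(1)}$ shared multiplications and a small correction for each nonzero entry. The shared multiplications are hardly more numerous than the inputs, so we can apply the identity to them again until the matrices have size one.

\subsection{Related Work - the Thin Product Algorithm of Alman and Vassilevska Williams}

The closest precedent for Theorem~\ref{thm:product} is due to Alman and Vassilevska Williams \cite{AV26}. For $D\le N^{1/18}$, they compute any $\mu$ entries of an $N\times D$ by $D\times N$ product in $O(\mu D^{0.437}+N^2/D^{0.063})$ time. See \cite{KL26} for a simplified proof, and \cite{DS26} for an extension to larger inner dimensions. We take from \cite{AV26} the division into shared multiplications and corrections for individual entries. The way cross terms cancel in our identity follows the identity of Sch\"onhage \cite{Sch81} that they use. What we need beyond this is a shared part whose size is nearly linear in the input.

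Reusing the outputs of a direct sum as new summands is the idea behind Sch\"onhage's asymptotic sum inequality \cite{Sch81}. Restricting polynomials to lines comes from private information retrieval (e.g., \cite{WY07}). We count low-degree monomials as in the cap set bound \cite{EG17}. Expanding a polynomial around residues modulo a prime power is used for multipoint evaluation in \cite{BGGKU22}.

\subsection{More Related Work}

Replacement paths take near-linear time in undirected graphs \cite{MMG89}, and also in directed graphs if a factor $1+\eps$ is allowed \cite{Ber10}. The single source version in unweighted directed graphs takes $\Ot(m\sqrt n+n^2)$ time \cite{CM20}.

Step 1 uses the slab decomposition of Harada and Terao \cite{HT26} and standard ball growing \cite{Awe85}. Gu, Polak, Vassilevska Williams and Xu \cite{GPVX21} exploited monotonicity for single source replacement paths. Hashing and then subtracting false matches, as in Step 3, is modeled on the monotone min-plus product of Chi, Duan, Xie and Zhang \cite{CDXZ22}. Step 2 uses hitting sets in the manner of Ullman and Yannakakis \cite{UY91}, and derandomizes them through a small family of critical sets, following \cite{ACC19}.

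\subsection{Outline}

Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:overview} carries out Step 1 and derives Theorem~\ref{thm:main} from a lemma on nested sources. Section~\ref{sec:nested} proves that lemma from Theorem~\ref{thm:product}. Sections~\ref{sec:product} and~\ref{sec:lower} prove Theorems~\ref{thm:product} and~\ref{thm:lower}.

\section{Preliminaries}\label{sec:prelim}

We use a word RAM with $O(\log n)$-bit words, and assume that $n$ is sufficiently large in terms of all constants. Dictionaries are balanced search trees, and $\Ot$ hides polylogarithmic factors. We write $[a]=\{0,\ldots,a-1\}$, and $\deg(v)$ for the sum of the in-degree and out-degree of $v$.

We may assume that every vertex is reachable from $s$. Let $P=\langle v_0,\ldots,v_h\rangle$, $e_j=(v_j,v_{j+1})$ and $G'=G\setminus E(P)$. The standard decomposition into a prefix, a detour and a suffix (see, e.g., \cite{RZ12,HT26}) gives
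\begin{equation}\label{eq:detour}
d_G(s,t,e_j)=\min_{x\le j<y}\big\{x+d_{G'}(v_x,v_y)+h-y\big\}.
\end{equation}
We also use the greedy hitting set algorithm.

\begin{lemma}[see \cite{ACC19}]\label{lem:greedy}
Given $q\le n^{O(1)}$ subsets of $V$, each of size $\ell$, one can deterministically find in $\Ot(q\ell)$ time a set of $\Ot(n/\ell)$ vertices that meets all of them.
\end{lemma}

In Sections~\ref{sec:overview} and~\ref{sec:nested} we fix $0<\eps\le 1/10$, and $\gamma$ is the constant given by Theorem~\ref{thm:product}.

\section{Deterministic Replacement Paths below $m\sqrt n$ - an Overview}\label{sec:overview}

\begin{definition}[Nested sources]
An instance consists of an unweighted directed graph $H$ on $V$, an integer $L$, and functions $\sigma_0\ge\sigma_1\ge\cdots\ge\sigma_{L-1}$ from $V$ to $\{0,\ldots,2L\}$, ordered pointwise. The task is to compute all labels
\[
a_i(v)=\min_{u\in V}\{\sigma_i(u)+d_H(u,v)\}.
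\]
\end{definition}

The labels lie in $\{0,\ldots,2L\}$ and are nonincreasing in $i$. Section~\ref{sec:nested} proves the following.

\begin{lemma}\label{lem:nested}
If $H$ has $n$ vertices and at most $m$ edges, and $\sqrt n\le L\le n^{2/3}$, then the nested sources problem can be solved deterministically in $\Ot\big(L(mn^{-\gamma/10}+n^{1+4\eps})\big)$ time.
\end{lemma}

\subsection{Step 1: the Method of Slabs and Balls - Reducing to Nested Sources}

\begin{lemma}\label{lem:reduction}
For $\sqrt n\le L\le n^{2/3}$, the replacement paths problem reduces deterministically, in $\Ot(mn/L+nL)$ time, to one nested sources instance with parameter $L$ on a subgraph of $G$.
\end{lemma}

\begin{proof}
{\bf Slabs.} As in \cite{HT26}, choose $z\in[L]$ such that $R_1=\{u: d_G(s,u)\equiv z \pmod L\}$ has at most $n/L$ vertices. The \emph{slab} of $u$ is $\lfloor (d_G(s,u)-z)/L\rfloor$. An edge that increases the slab ends in $R_1$. Let $H$ consist of the edges of $G'$ whose endpoints are in the same slab. Put $\pos(x)=(x-z)\bmod L$. The value $x-\pos(x)$ is the same for all vertices $v_x$ of one slab.

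{\bf Balls.} Process $v_0,\ldots,v_h$ in order, removing vertices from a copy of $H$. If $v_x$ is still present, grow a breadth-first ball from it. Stop at the first radius for which the next layer has at most $\theta=(\log_2 n)/L$ times as many vertices as the ball. Put that layer into $R_2$, and remove both the ball and the layer. Since $(1+\theta)^L\ge n$, each radius is less than $L$. The balls are disjoint, so $|R_2|\le\theta n$. The process takes $O(m+n)$ time.

{\bf Candidates.} For each pivot $r\in R=R_1\cup R_2$, run breadth-first searches from and to $r$ in $G'$. Using prefix and suffix minima, compute for every $j$
\begin{equation}\label{eq:pivot}
\min_{x\le j}\{x+d_{G'}(v_x,r)\}+\min_{y>j}\{d_{G'}(r,v_y)+h-y\}.
\end{equation}
This takes $\Ot(mn/L)$ time in total.

Next set $\sigma_i(v_x)=\pos(x)$ whenever $\pos(x)\le i$, and set all other values of $\sigma_i$ to $2L$. Solve this nested sources instance on $H$. For each $j$, let $i=\pos(j)$. For each $y>j$ with $v_y$ in the slab of $v_j$ and $a_i(v_y)<2L$, form the value
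\begin{equation}\label{eq:short}
(j-i)+a_i(v_y)+h-y.
\end{equation}
This takes $O(nL)$ time. For $e_j$ we output the least of the values \eqref{eq:pivot} and \eqref{eq:short}.

{\bf Correctness.} A finite value \eqref{eq:pivot} is the length of a walk from $s$ to $t$ avoiding $e_j$. So is a value \eqref{eq:short}: a label below $2L$ equals $\pos(x)+d_H(v_x,v_y)$ for some $x\le j$ in the same slab, and $x=(j-i)+\pos(x)$.

Conversely, let $Q$ be a path in $G'$ from $v_x$ to $v_y$ that attains \eqref{eq:detour}. If $Q$ meets $R$, then \eqref{eq:pivot} finds the optimum. Otherwise the slab never increases along $Q$. As $x<y$, it is constant, so $Q$ lies in $H$ and in the slab of $v_j$.

Let $U$ be the union of the balls grown while processing $v_0,\ldots,v_j$. Then $v_x\in U\cup R_2$, and every edge of $H$ leaving $U$ ends in $R_2$. Hence $Q$ stays in $U$. So $d_H(v_{x'},v_y)<L$ for some $x'\le j$, and $v_{x'}$ lies in the same slab. It follows that $a_i(v_y)<2L$. Since also $a_i(v_y)\le\pos(x)+|Q|$, the value \eqref{eq:short} is at most the optimum.
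\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $L=\lceil n^{1/2+\gamma/20}\rceil$ in Lemmas~\ref{lem:reduction} and~\ref{lem:nested}. The total time is
\[
\Ot\big(mn^{1/2-\gamma/20}+n^{3/2+4\eps+\gamma/20}\big)=O\big(mn^{1/2-\gamma/21}+n^{3/2+5\eps}\big).
\]
Replacing $\eps$ by $\eps/5$ proves the bound. For $m\ge n^{1+\eps}$, apply this bound with $\eps/2$.
\end{proof}

\section{Deterministic Search from Nested Sources}\label{sec:nested}

Let $T=\lceil n^{\gamma/10}\rceil$. Split $[L]$ into $k=\lceil L/T\rceil$ \emph{blocks} of at most $T$ consecutive indices. For a block $b$, let $\hat a_b$ be the label function of its last index. We compute all $\hat a_b$ by Dijkstra's algorithm in $\Ot(k(m+n))$ time. Note that
\[
\hat a_b\le a_i\quad (i\in b),\qquad \hat a_b(v)\le \hat a_b(u)+d_H(u,v).
\]
Let $D_b$ be the DAG of the edges $(u,v)$ of $H$ with $\hat a_b(v)=\hat a_b(u)+1$. By the second inequality, every path of $D_b$ is a shortest path of $H$.

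We can afford to read the graph a polylogarithmic number of times per block, but not once per index. So all combinatorial structure will be computed per block.

\subsection{Step 2: the Method of Common Ancestors - Defining the Levels}

Let $\Delta=\lceil n^{3\eps}\rceil$ and $\Lambda=\lceil\sqrt{n/\Delta}\rceil$. A vertex is \emph{hot} in $D_b$ if its in-degree there is at least $\Delta$, and \emph{cold} otherwise. Every vertex counts as its own ancestor.

\begin{lemma}\label{lem:levels}
In $\Ot(k(m+n\Delta))$ time one can compute integers $0\le\lev_b(v)\le (n+1)^2$ such that:
\begin{enumerate}
\item For each edge $(u,v)$ of $D_b$ we have $\lev_b(u)\le\lev_b(v)$, with strict inequality if $v$ is hot in $D_b$.
\item For each vertex $v$, the values $\lev_b(v)$ over all blocks $b$ include only $\Ot(\Lambda)$ distinct numbers.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\hd_b(v)$ be the largest number of hot vertices on a path of $D_b$ ending at $v$. On a path attaining this maximum, the $j$-th hot vertex has $\hd_b=j$. One pass in topological order computes $\hd_b$. It also gives each hot vertex with $\hd_b=j>1$ a pointer to a hot ancestor with $\hd_b=j-1$.

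For each $b$, choose $j_b\in\{\Lambda+1,\ldots,2\Lambda\}$ such that at most $n/\Lambda$ hot vertices have $\hd_b=j_b$. From each such vertex $w$, follow pointers to obtain a chain of $\Lambda$ hot ancestors. Take $\Delta$ in-neighbors in $D_b$ of each of them. The chain has distinct labels $\hat a_b$, so this gives a \emph{critical set} of $\Lambda\Delta$ distinct ancestors of $w$.

The critical sets have total size at most $kn\Delta$. By Lemma~\ref{lem:greedy} we find vertices $c_1,\ldots,c_g$ that meet all of them, where $g=\Ot(n/(\Lambda\Delta))=\Ot(\Lambda)$. A vertex with $\hd_b\ge2\Lambda$ has a hot ancestor with $\hd_b=j_b$, and hence has some $c_i$ as an ancestor.

If $v$ has an ancestor in $D_b$ among $c_1,\ldots,c_g$, let $c_i$ be the one of largest index and set
\[
\lev_b(v)=i(n+1)+\hat a_b(v)-\hat a_b(c_i)=i(n+1)+d_H(c_i,v).
\]
Otherwise put $i=0$ and $\lev_b(v)=\hd_b(v)$, which is less than $2\Lambda$. This takes one more pass over each DAG.

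Along an edge of $D_b$, the index $i$ cannot decrease. If it increases, so does the level. If it stays equal and positive, the level increases by one. If it stays zero, the level is $\hd_b$, which does not decrease and which increases on entering a hot vertex. This proves the first property. For the second, $d_H(c_i,v)$ does not depend on $b$, so $v$ has at most $g+2\Lambda$ possible levels.
\end{proof}

\subsection{Step 3: the Method of Hashing Keys - Moving Bits along Edges}

\begin{definition}[Patterns and transfers]
A \emph{pattern} assigns to each vertex $v$ two sets $\Out(v)$ and $\In(v)$, each of at most $n$ keys. A vertex is \emph{active} if one of its sets is nonempty, and only active vertices are listed. The \emph{load} $\lambda(v)$ is $\max\{|\Out(v)|,|\In(v)|,\lceil n^\eps\rceil\}$ for active vertices and $0$ for the others. Put
\[
W_0=\sum_v\lambda(v),\qquad W_1=\sum_v\deg(v)\lambda(v).
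\]
A \emph{transfer} receives a bit $y(u,\kappa)$ for each $u$ and each $\kappa\in\Out(u)$. For each $v$ and each $\kappa\in\In(v)$, it returns the OR of $y(u,\kappa)$ over the edges $(u,v)$ of $H$ with $\kappa\in\Out(u)$.
\end{definition}

\begin{lemma}\label{lem:transfer}
A pattern can be preprocessed in $\Ot(W_0+W_1)$ time so that each transfer takes $\Ot(W_1n^{-\gamma/2}+W_0n^{2\eps})$ time.
\end{lemma}

\begin{proof}
Let $g$ be the largest power of two not exceeding $n^{\gamma/2}$. For a power of two $a$, let $E_a$ be the set of edges between active vertices whose larger endpoint load lies in $(a/2,a]$. Charging each edge to that endpoint gives $\sum_a a|E_a|\le2W_1$. We treat each nonempty $E_a$ separately and take the OR of the results.

An edge of $E_a$ whose smaller load is at most $a/g$ has at most $a/g$ matching keys. We list these in advance and handle them directly in each transfer. Let $E'$ be the remaining edges of $E_a$. They have at most $gW_0/a$ endpoints.

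{\bf Choosing a hash function.} For a function $\chi$ on keys, a \emph{collision} consists of an edge $(u,v)\in E'$ and distinct keys $\kappa\in\Out(u)$, $\kappa'\in\In(v)$ with $\chi(\kappa)=\chi(\kappa')$. A constant function has at most $a^2|E'|$ collisions. We append $\log_2(ag)$ bits to it, one at a time.

To append a bit, go through the keys in any order. Give each key the bit that preserves fewer of its collisions with earlier keys. Each collision is decided when its later key is processed, so at most half of the collisions survive. To compare the two choices, we maintain for each set $\Out(v)$ and $\In(v)$ the number of processed keys with each new hash value. An occurrence of a key at a vertex then costs $O(1)$ lookups per incident edge of $E'$. Thus one bit takes $\Ot(a|E'|)$ time.

The final function has range $[ag]$ and at most $a|E'|/g$ collisions. We list them in $\Ot(a|E'|)$ time, by looking up the hash value of each key of $\Out(u)$ in $\In(v)$ for each $(u,v)\in E'$.

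{\bf Performing a transfer.} On the endpoints of $E'$, let $A[v,u]=1$ if $(u,v)\in E'$ and $A[v,u]=0$ otherwise. Let $Y[u,j]$ be the sum of the bits $y(u,\kappa)$ with $\chi(\kappa)=j$. For $\kappa'\in\In(v)$, take $(AY)[v,\chi(\kappa')]$ and subtract $y(u,\kappa)$ for every collision involving $v$ and $\kappa'$ on the receiving side. What remains is the number of ones in the required OR.

Since $ag\ge n^\eps$, Theorem~\ref{thm:product} computes $AY$ in time
\[
O\big(ag\,|E'|\,n^{-\gamma}+g^2W_0n^\eps\big).
\]
The listed matches and collisions cost $\Ot(a|E_a|/g)$. Summing over $a$, and using $g^2\le n^\gamma\le n^\eps$, proves the lemma.
\end{proof}

\subsection{Reachability in All the DAGs at Once}

\begin{lemma}\label{lem:closure}
After $\Ot(k(m+n\Delta))$ preprocessing time, the following query can be answered in $\Ot(k(mn^{-\gamma/2}+n\Delta))$ time: given a set $Q_b\subseteq V$ for each block $b$, find for each $b$ the vertices reachable from $Q_b$ in $D_b$.
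\end{lemma}

\begin{proof}
{\bf Preprocessing.} Compute the levels of Lemma~\ref{lem:levels}. We define patterns indexed by integers $\rho$. For each block $b$, vertex $v$ and integer $0\le j\le 2\log_2(n+1)$, let $\ell=\lev_b(v)$ and
\begin{itemize}
\item put the key $(b,\hat a_b(v)+1)$ into $\Out(v)$ in pattern $(\lfloor \ell/2^j\rfloor+1)2^j$;
\item put the key $(b,\hat a_b(v))$ into $\In(v)$ in pattern $\lfloor \ell/2^j\rfloor2^j$.
\end{itemize}
An edge of $H$ can match on a key of block $b$ only if it is an edge of $D_b$. Conversely, let $(u,v)$ be an edge of $D_b$ with $\lev_b(u)<\lev_b(v)$. Taking $j$ to be the highest bit in which the two levels differ shows that the edge matches in a pattern $\rho$ with $\lev_b(u)<\rho\le\lev_b(v)$.

Each vertex has $\Ot(k)$ keys over all patterns, and by Lemma~\ref{lem:levels} it is active in $\Ot(\Lambda)$ patterns. Its total load is therefore $\Ot(k+n^\eps\Lambda)$. This is $\Ot(k)$, because $n^\eps\Lambda=O(n^{1/2-\eps/2})$ and $k\ge\sqrt n/T$. Thus the sums of $W_0$ and $W_1$ over all patterns are $\Ot(kn)$ and $\Ot(km)$. We preprocess every nonempty pattern by Lemma~\ref{lem:transfer}.

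{\bf Query.} Mark the vertices of $Q_b$ in $D_b$. Go through the integers $\rho$ that occur as a level or as the index of a nonempty pattern, in increasing order, and do the following.
\begin{enumerate}
\item Perform a transfer on pattern $\rho$, with the current marks as input bits. Mark $v$ in $D_b$ if it receives a one on a key of block $b$.
\item For each $b$ in which level $\rho$ occurs, visit the vertices of that level in increasing order of $\hat a_b$. Mark a cold vertex if one of its in-neighbors in $D_b$ is marked.
\end{enumerate}

Only reachable vertices are marked. We show by induction on the visiting order that a reachable vertex $v$ is marked by the end of its visit. If $v\notin Q_b$, it has a reachable in-neighbor $u$, which is visited earlier. If $v$ is cold, the second operation marks it. If $v$ is hot, then $\lev_b(u)<\lev_b(v)$. The edge then matches in a transfer performed after the visit to $u$ and before the visit to $v$.

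The transfers take $\Ot(k(mn^{-\gamma/2}+n^{1+2\eps}))$ time in total, and the visits take $\Ot(kn\Delta)$ time.
\end{proof}

\subsection{Proof of Lemma \ref{lem:nested}}

For $i\in b$, the \emph{excess} of $v$ is $a_i(v)-\hat a_b(v)\ge0$. Let $X=T^2$, and let $S_i^j$ be the set of vertices of excess at most $j$. We compute these sets in phases $j=0,\ldots,X$, starting from $S_i^{-1}=\emptyset$. Before phase $j$ we therefore know $a_i$ on $S_i^{j-1}$.

\medskip\noindent{\bf One phase.}
Let $Q_i^j$ be the union of $S_i^{j-1}$, the set $\{v:\sigma_i(v)\le\hat a_b(v)+j\}$, and the set
\begin{equation}\label{eq:seeds}
\big\{v:\ a_i(u)+1=\hat a_b(v)+j\text{ for some edge $(u,v)$ of $H$ with $u\in S_i^{j-1}$}\big\}.
\end{equation}
We claim that $S_i^j$ is the set of vertices reachable from $Q_i^j$ in $D_b$.

All vertices of $Q_i^j$ have excess at most $j$, and the excess cannot increase along an edge of $D_b$. This gives one inclusion. For the other, let $v$ have excess exactly $j$, and use induction on $a_i(v)$. If $a_i(v)=\sigma_i(v)$, then $v\in Q_i^j$. Otherwise some edge $(u,v)$ has $a_i(u)=a_i(v)-1$. Since $\hat a_b(v)\le\hat a_b(u)+1$, the excess of $u$ is at most $j$, with equality only if $(u,v)\in D_b$. In the case of equality we apply induction to $u$. Otherwise $v$ belongs to \eqref{eq:seeds}. This proves the claim.

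To compute \eqref{eq:seeds} we use one additional pattern, preprocessed once:
\[
\Out(v)=\In(v)=\big\{(b,\lfloor\hat a_b(v)/X\rfloor),\ (b,\lfloor\hat a_b(v)/X\rfloor+1)\ :\ b\text{ a block}\big\}.
\]
All its loads equal $2k$. The keys of $v$ include $(b,\lfloor\tau/X\rfloor)$ for every $\tau$ from $\hat a_b(v)$ to $\hat a_b(v)+X$.

Choose one index $i$ from each block, and a residue $\rho\in[X]$. Perform a transfer in which $y(u,(b,q))=1$ exactly when $u\in S_i^{j-1}$ and $a_i(u)+1=qX+\rho$. If $\hat a_b(v)+j=qX+\rho$, then the output at $(v,(b,q))$ says whether $v$ belongs to \eqref{eq:seeds}. So $TX$ transfers find these sets for all indices. After that, $T$ queries to Lemma~\ref{lem:closure} complete the phase.

All phases together use $O(TX^2)=O(T^5)=O(n^{\gamma/2})$ transfers and queries. Each takes $\Ot(k(mn^{-\gamma/2}+n\Delta))$ time. Including preprocessing, the total is $\Ot(k(m+n^{1+4\eps}))$.

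\medskip\noindent{\bf Large excess.}
For each $i$ it remains to find the labels on $U_i=V\setminus S_i^X$. Initialize each $v\in U_i$ with the minimum of $\sigma_i(v)$ and the values $a_i(u)+1$ over its in-neighbors $u\notin U_i$. Then run Dijkstra's algorithm on $H[U_i]$. This takes $\Ot(n+\sum_{v\in U_i}\deg(v))$ time.

If $v\in U_i$, then the label of $v$ drops by more than $X$ within the block of $i$. Its total drop is at most $2L$, so this happens in at most $2L/X$ blocks. Hence $v\in U_i$ for at most $2LT/X=2L/T$ indices, and these searches take $\Ot(nL+mL/T)$ time in total. As $k=O(L/T)$, the lemma follows. \qed

\section{Deterministic Sparse Matrix Products}\label{sec:product}

In this section we prove Theorem~\ref{thm:product}. The notation is local to the section.

\subsection{The Method of Dropping Degrees - Defining the Identity}

Consider vectors with coordinates in $[B]\times[N]\times[D]$. Let $\Pi_{bu}$ be the $D\times BND$ matrix that selects the coordinates $(b,u,\cdot)$. The next lemma writes each inner product $\langle\Pi_{bu}x,\Pi_{bv}y\rangle$ as a short combination of $R$ shared products, minus $w$ products of its own.

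\begin{lemma}\label{lem:identity}
There is an absolute constant $C$ with the following property. For every $0<\alpha<1/4$ and every integer $c\ge1$ there are $\eta>0$ and an integer $N_0\ge2$ such that, for every sufficiently large power $N$ of $N_0$, one can compute in $O(N^C)$ time:
\begin{itemize}
\item integers $B,D,R,w$ with $N^{1-3\alpha}\le B\le N$, $\ D\le N^\alpha$, $\ R\le N^{2+2\alpha}$ and $w\le DN^{-\eta}$;
\item two $R\times BND$ matrices $S$ and $S'$;
\item for each $b\in[B]$ and $u,v\in[N]$, two $w\times BND$ matrices $U_{buv},U'_{buv}$, and a diagonal $R\times R$ matrix $\Gamma_{buv}$ with at most $N^{2\alpha}$ nonzero entries,
\end{itemize}
such that, for all $b,u,v$,
\begin{equation}\label{eq:identity}
\Pi_{bu}^\top\Pi_{bv}\equiv S^\top\Gamma_{buv}S'-U_{buv}^\top U'_{buv}\pmod{N^c}.
\end{equation}
\end{lemma}

The idea is to give every $b$ its own family of parallel flats and its own polynomials. On the flats of $b$, the polynomials of $b$ span a constant fraction of all functions. The polynomials of every other $b'$ lose a little degree there, and this confines all of them to one exponentially smaller space.

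\begin{proof}
{\bf Parameters.} Let $k=\lceil2/\alpha\rceil$. Choose a prime $p$ so large that $q=\lfloor\alpha p/(8k)\rfloor$ satisfies
\[
q\ge2,\qquad q^{(1-2\alpha)k}\ge 2p^{(1-3\alpha)k},\qquad p\ge2^{(c+4)/\alpha}.
\]
This is possible because $q$ grows linearly in $p$. Put
\[
N_0=p^k,\qquad N=p^{kr},\qquad h=p^r,\qquad e=ckr,\qquad d=k(q-1),
\]
where $r$ is large. Then $h^2\le N^\alpha$ and $d\le\alpha p/8$. We work over the ring $\mathcal R=\Z/p^e\Z$, where $p^e=N^c$.

Greedily choose a maximal code $\mathcal B\subseteq([q]^k)^r$ whose words differ pairwise in at least $2\alpha r$ of their $r$ positions. Each word excludes at most $2^rq^{2\alpha kr}$ words. Hence $B=|\mathcal B|$ satisfies $N^{1-3\alpha}\le B\le N$. We identify $[B]$ with $\mathcal B$, and $[N]$ with $([p]^k)^r$.

{\bf Flats.} A \emph{point} is a tuple $\omega=((t_j,\xi_j))_{j=1}^r$ with $t_j\in\Z$ and $\xi_j\in\Z^k$. Define
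\[
Z_{bu}=\big\{\,((t_j,\ u_j+t_jb_j))_{j=1}^r\ :\ t\in[p]^r\,\big\}.
\]
The coordinates are not reduced modulo $p$. For fixed $b$, the $N$ flats $Z_{bu}$ together contain exactly one point from each residue class modulo $p$.

We view a function on a flat as a function of $t\in[p]^r$. The monomials $t^z$, $z\in[p]^r$, form a basis of these functions over $\mathcal R$, because the Vandermonde determinant on $[p]$ is a unit.

{\bf Exponents.} Write $|z|=\sum_jz_j$, and let
\begin{align*}
\mathcal L&=\{z\in[p]^r:\ |z|\le r(p-1)/2-\alpha r\},\\
\mathcal M&=\{z\in[p]^r\setminus\mathcal L:\ |z|\le r(p-1)/2,\text{ and $z_j<d$ for at most $\alpha r$ indices $j$}\}.
\end{align*}
By Hoeffding's inequality, $|\mathcal L|\le h\exp(-2\alpha^2r/p^2)$, which is at most $h/8$ for large $r$. By symmetry, at least half of all $z$ have $|z|\le r(p-1)/2$. By Markov's inequality, at most $h/8$ have more than $\alpha r$ coordinates below $d$. So $|\mathcal M|\ge h/4$.

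Set $D=|\mathcal M|^2$ and $w=|\mathcal L|^2$. Then $D\le N^\alpha$, and for large $r$,
\[
w/D\le16\exp(-4\alpha^2r/p^2)\le N^{-\eta},\qquad\text{where }\eta=\frac{\alpha^2}{kp^2\ln p}.
\]
Let $W$ be the span of the monomials $t^z$ with $z\in\mathcal L$.

{\bf Polynomials.} For $\beta\in[q]^k$, a scalar variable $t$, and $\xi=(\xi^1,\ldots,\xi^k)$, let
\[
g_\beta(t,\xi)=\prod_{i=1}^k\ \prod_{a\in[q]\setminus\{\beta^i\}}\frac{\xi^i-at}{\beta^i-a}.
\]
The denominators are units in $\mathcal R$. This polynomial is homogeneous of degree $d$. For $\beta'\in[q]^k$, the value $g_\beta(1,\beta')$ is $1$ if $\beta'=\beta$ and $0$ otherwise.

For $a\in[p]$, let $f_{\beta,a}=t^a$ if $a<d$, and $f_{\beta,a}=t^{a-d}g_\beta$ otherwise. Substitute $\xi=\xi_0+t\beta'$ for a constant vector $\xi_0$. The result has degree at most $a$ in $t$, and its coefficient of $t^a$ is $f_{\beta,a}(1,\beta')$. So it is monic of degree $a$ if $\beta'=\beta$. It has degree at most $a-1$ if $\beta'\ne\beta$ and $a\ge d$.

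For $b\in\mathcal B$ and $z\in\mathcal M$, define $\phi_{b,z}(\omega)=\prod_{j=1}^r f_{b_j,z_j}(t_j,\xi_j)$. On each flat $Z_{bu}$ we have:
\begin{enumerate}
\item[(a)] $\phi_{b,z}$ equals $t^z$ plus a combination of monomials that properly divide $t^z$.
\item[(b)] $\phi_{b',z}\in W$ for every $b'\ne b$.
\end{enumerate}
Indeed, in (b) there are at least $2\alpha r-\alpha r$ positions with $b'_j\ne b_j$ and $z_j\ge d$. Each of them loses a degree, so the total degree is at most $|z|-\alpha r$. All individual degrees stay below $p$.

By (a), the functions $\phi_{b,z}$ for $z\in\mathcal M$, together with $t^z$ for $z\notin\mathcal M$, form a basis on $Z_{bu}$. Take the dual basis with respect to summation over $Z_{bu}$. For $z\in\mathcal M$, let $\psi_{b,u,z}$ be the element dual to $\phi_{b,z}$. It is orthogonal to $W$, since $\mathcal L$ and $\mathcal M$ are disjoint. Extend it to all points so that it depends only on the residue class modulo $p$ and vanishes on the classes that miss $Z_{bu}$. In particular, it vanishes on $Z_{bu'}$ for $u'\ne u$.

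{\bf Encoding.} Identify $[D]$ with $\mathcal M\times\mathcal M$. For $x,y\in\mathcal R^{BND}$, define
\begin{align*}
F(\omega,\omega')&=\sum_{b,u,z,z'}x_{b,u,(z,z')}\;\psi_{b,u,z}(\omega)\;\phi_{b,z'}(\omega'),\\
G(\omega,\omega')&=\sum_{b,v,z,z'}y_{b,v,(z,z')}\;\phi_{b,z}(\omega)\;\psi_{b,v,z'}(\omega').
\end{align*}
Fix $b,u,v$. Restrict to $Z_{bu}\times Z_{bv}$, with parameters $(t,t')$, and let $\langle\cdot,\cdot\rangle$ denote the sum of the pointwise product over this set. Write $F=F_0+F_1$ and $G=G_0+G_1$, where $F_0$ and $G_0$ collect the terms with first index $b$.

Only the terms with index $u$ survive in $F_0$, and only those with index $v$ survive in $G_0$. By duality,
\[
\langle F_0,G_0\rangle=\langle\Pi_{bu}x,\Pi_{bv}y\rangle.
\]
By (b), $G_1$ lies in $W$ as a function of $t$. As $F_0$ is orthogonal to $W$ in that variable, $\langle F_0,G_1\rangle=0$. In the same way, summing over $t'$ gives $\langle F_1,G_0\rangle=0$.

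Again by (b), we can write $F_1=\sum_{z'\in\mathcal L}F^{z'}(t)\,t'^{z'}$ and $G_1=\sum_{z\in\mathcal L}t^z\,G^z(t')$. Thus
\[
\langle F_1,G_1\rangle=\sum_{z,z'\in\mathcal L}\Big(\sum_tF^{z'}(t)\,t^z\Big)\Big(\sum_{t'}G^z(t')\,t'^{z'}\Big).
\]
This is a sum of $w$ products of a linear form in $x$ and a linear form in $y$. Take these forms as the rows of $U_{buv}$ and $U'_{buv}$. We have shown that
\begin{equation}\label{eq:flat}
\langle\Pi_{bu}x,\Pi_{bv}y\rangle=\sum_{Z_{bu}\times Z_{bv}}FG\ -\ \langle U_{buv}x,\,U'_{buv}y\rangle .
\end{equation}

{\bf A common set of evaluation points.} The product $FG$ is a function on $\Z^\kappa$, where $\kappa=2(k+1)r$. On each residue class modulo $p$ it agrees with a polynomial over $\mathcal R$, since the functions $\psi$ are constant there. So for $a\in[p]^\kappa$, the function $\Phi(\tau)=(FG)(a+p\tau)$ is a polynomial of total degree less than $e$: all higher terms are divisible by $p^e$.

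Let $J=\{\sigma\in\Z_{\ge0}^\kappa:|\sigma|<e\}$. Newton's interpolation formula gives
\[
\Phi(\tau)=\sum_{\sigma\in J}\binom{\tau}{\sigma}\sum_{0\le\sigma'\le\sigma}(-1)^{|\sigma-\sigma'|}\binom{\sigma}{\sigma'}\Phi(\sigma'),
\]
where the binomial coefficients are products over the coordinates. So each value of $FG$ is an integer combination of its values on at most $|J|$ points of
\[
\Omega=\{a+p\sigma:\ a\in[p]^\kappa,\ \sigma\in J\},
\]
with coefficients independent of $x$ and $y$. Moreover, $|J|\le2^{\kappa+e}\le2^{(c+4)kr}\le N^\alpha$.

Let $Sx$ and $S'y$ list the values of $F$ and $G$ on $\Omega$. Then $R=|\Omega|=N^2h^2|J|\le N^{2+2\alpha}$. The sum in \eqref{eq:flat} has $h^2$ terms, so it equals $\langle Sx,\Gamma_{buv}S'y\rangle$ for a diagonal matrix with at most $h^2|J|\le N^{2\alpha}$ nonzero entries. This proves \eqref{eq:identity}.

All objects above have size polynomial in $N$ with an absolute exponent. They are obtained by greedy selection, evaluation, and Gaussian elimination with unit pivots, which gives the time bound.
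\end{proof}

\subsection{The Method of Regrouping - Applying the Identity Recursively}

An \emph{instance} is a pair $(A,Y)$ whose product $AY$ is wanted. The matrix $A$ is square and is given by its nonzero entries.

\begin{lemma}\label{lem:step}
Use the data of Lemma~\ref{lem:identity}, and assume $N^c\le n^{O(1)}$. Consider $B$ instances $(A^b,Y^b)$, in which the $A^b$ have side $Nz'$ and $\mu$ nonzero entries in total, and the $Y^b$ have $DK'$ columns. Modulo $N^c$, they reduce to $R$ instances of side $z'$ with $K'$ columns and at most $N^{2\alpha}\mu$ nonzero entries in total. The reduction takes time
\[
O(\mu wK')+\Ot(\mu N^{2\alpha})+O(N^Cz'K'),
\]
after increasing the absolute constant $C$ if necessary.
\end{lemma}

\begin{proof}
Index the rows and columns of $A^b$ by $[N]\times[z']$, and the columns of $Y^b$ by $[D]\times[K']$. For $j\in[z']$, let $Y_j$ be the $BND\times K'$ matrix with
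\[
Y_j[(b,v,a),l]=Y^b[(v,j),(a,l)].
\]
Form $Z_i$ from the products $A^bY^b$ in the same way, and abbreviate $A^{buv}_{ij}=A^b[(u,i),(v,j)]$. By \eqref{eq:identity},
\begin{align*}
Z_i&=\sum_{b,u,v,j}A^{buv}_{ij}\,\Pi_{bu}^\top\Pi_{bv}Y_j\\
&\equiv S^\top\sum_j\Big(\sum_{b,u,v}A^{buv}_{ij}\Gamma_{buv}\Big)(S'Y_j)\ -\ \sum_{b,u,v}U_{buv}^\top\sum_jA^{buv}_{ij}\,(U'_{buv}Y_j).
\end{align*}
All multiplications by $S'$, $S^\top$, $U'_{buv}$ and $U_{buv}^\top$ take $O(N^Cz'K')$ time in total. The sums over $j$ in the second term take $O(wK')$ time per nonzero entry.

In the first term, the matrix in parentheses is diagonal. So for each $\rho\in[R]$, computing row $\rho$ of the sum over $j$ for all $i$ is one new instance. Its sparse matrix has entries $\sum_{b,u,v}A^{buv}_{ij}\Gamma_{buv}[\rho,\rho]$, and row $j$ of its dense matrix is row $\rho$ of $S'Y_j$. Each old nonzero entry contributes to at most $N^{2\alpha}$ new ones, and we collect the contributions by sorting.
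\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:product}]
{\bf Parameters.} Let $\ell=\lceil2(C+2)/\eps\rceil$ and $\nu=n^{1/\ell}$. We use at most $\ell$ stages. Put $c_1=1$ and $c_{j+1}=2c_j+3$. Stage $j$ uses Lemma~\ref{lem:identity} with $c=\ell(2c_j+2)$ and a parameter $\alpha_j$, which yields a constant $\eta_j$.

The corrections of a stage must pay for the nonzero entries created by all earlier stages. We therefore choose the $\alpha_j$ from the last stage backwards:
\[
\alpha_\ell=\alpha=\eps/10,\qquad \alpha_j=\min\{\alpha_{j+1},\ \eta_{j+1}/(4\ell)\}.
\]
At stage $j$, let $N$ be the least power of the corresponding $N_0$ that is at least $\nu$. Then $N=\Theta(\nu)$.

{\bf Algorithm.} Stage $j$ receives $I_j$ instances of side $z_j\le n$, each with at most $K$ columns. They have $\mu_j$ nonzero entries in total, and all entries are integers in $[0,n^{c_j}]$. Initially $I_1=1$, $z_1=z$ and $\mu_1=\mu$.

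If $z_j=1$, we multiply directly in $O(I_jK)$ time. Otherwise we pad with zeros so that the number of instances is divisible by $B$, the side by $N$, and the number of columns by $D$. We apply Lemma~\ref{lem:step} to each group of $B$ instances and pass all new instances to stage $j+1$.

The true products at stage $j$ have entries at most $n^{2c_j+1}<N^c$, so their residues determine them. We represent the new entries by residues in $[0,N^c)$, and $N^c\le n^{c_{j+1}}$. Hence the algorithm is exact, and all numbers occupy $O(1)$ words. Since $z_{j+1}\le\lceil z/\nu^j\rceil$, the side is $1$ after at most $\ell$ stages.

{\bf Cost of the nonzero entries.} We have $\mu_{j+1}=O(\mu_j\nu^{2\alpha_j})$. Therefore
\[
\mu_j=O(\mu\nu^{\eta_j/2})\quad(j\le\ell),\qquad \mu_j\nu^{2\alpha_j}=O(\mu n^{2\alpha}).
\]
As $D\le K$, the new instances have $K'\le2K/D$ columns. So the terms $O(\mu wK')$ of Lemma~\ref{lem:step} sum at stage $j$ to $O(\mu_jK\nu^{-\eta_j})=O(\mu K\nu^{-\eta_j/2})$. The terms $\Ot(\mu N^{2\alpha})$ sum to $\Ot(\mu n^{\eps/5})=O(\mu Kn^{-\eps/2})$, because $K\ge n^\eps$.

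{\bf Cost of the dense matrices.} We have
\[
I_{j+1}=\lceil I_j/B\rceil R=O(\nu^{2+2\alpha}+I_j\nu^{1+5\alpha}),
\]
so by induction $I_j=O(\nu^{1+(j-1)(1+5\alpha)})$. If index $j\ge2$ is reached, then $z_{j-1}>1$. This gives $z>\nu^{j-2}$, and hence $z_j\le2z/\nu^{j-2}$. Thus $I_jz_j=O(z\nu^2n^{5\alpha})$ for every $j$ that is reached.

All remaining work, including the construction of the identities and the final multiplications, therefore takes
\[
O(\nu^{C+2}n^{5\alpha}zK)=O(n^\eps zK)
\]
time per stage. The theorem follows with $\gamma=\min\{\eps/2,\ \min_j\eta_j/(2\ell)\}$.
\end{proof}

\section{A Conditional Lower Bound for Sparse Graphs}\label{sec:lower}

We apply the path gadget of \cite{VW18} to longer cycles.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Suppose such an algorithm exists, with $\beta\le1/2$. Fix $k\ge3$ and a directed graph with $M$ edges and no isolated vertices. By color-coding \cite{AYZ95}, it suffices to treat $O(\log M)$ colorings and to look for a cycle colored $0,1,\ldots,k-1$ in this order.

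Keep only the edges from color $i$ to color $i+1 \bmod k$. Redirect the edges entering each vertex $c$ of color $0$ to a new copy $c'$. We obtain a layered DAG, and must decide whether some $c$ reaches $c'$. Any such path has length $k$.

Split the vertices of color $0$ into $O(\sqrt M)$ groups of size $h=\lceil\sqrt M\rceil$, padding with dummy vertices. For a group $c_0,\ldots,c_{h-1}$, add to the DAG:
\begin{itemize}
\item a path $P=\langle v_0,\ldots,v_h\rangle$;
\item for $0\le x<h$, a path of length $2(h-x)$ from $v_x$ to $c_x$;
\item for $1\le y\le h$, a path of length $2y$ from $c'_{y-1}$ to $v_y$.
\end{itemize}
The resulting graph has $\Theta(M)$ vertices and edges.

An excursion that leaves $P$ at $v_x$ and next meets it at $v_y$ has length $2(h-x)+k+2y>|y-x|$. So $P$ is a shortest path. A path from $v_0$ to $v_h$ avoiding $e_j$ contains an excursion with $x\le j<y$, and hence has length at least $3h+k+(y-x)$. Consequently $d(v_0,v_h,e_j)=3h+k+1$ if and only if $c_j$ reaches $c'_j$.

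One replacement paths computation thus tests a whole group. We detect a $k$-cycle in $\Ot(\sqrt M\cdot M^{3/2-\beta})=\Ot(M^{2-\beta})$ time for every fixed $k$, contradicting the hypothesis.
\end{proof}

\section{Open Questions}

\begin{itemize}
\item Our saving deteriorates very quickly as the density approaches linear. Is there an absolute constant $c>0$ for which replacement paths can be computed in $\Ot(n^{3/2}(m/n)^{1-c})$ time?
\item We use unit edge lengths both to bound the total change of the labels and to turn a relaxation step into Boolean operations. With arbitrary polynomially bounded integer weights, can $mn$ be beaten by a polynomial factor whenever $m\ge n^{1+\Omega(1)}$?
\end{itemize}

\end{document}
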